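\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Zm}{\mathbb Z}
\newcommand{\Rm}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\qf}[1]{[\![#1]\!]}
\newcommand{\lto}{\rightsquigarrow}

\title{The anomalous Hall conductivity of a weakly disordered three-dimensional metal}
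\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Hall current in a magnetic metal with impurities. The metal is a multi-band lattice Hamiltonian in three dimensions with a curved Fermi surface, and the impurities are a Gaussian potential of small strength $\lambda$. The difficulty is that the Boltzmann approximation, which gives a conductivity of order $\lambda^{-2}$, carries no Hall current. The effect is a correction of relative order $\lambda^2$ to the kinetic limit. Starting from the Kubo formula, at and somewhat beyond the kinetic time scale, we prove that the Hall conductivity converges as $\lambda\to0$, and we identify the limit. It is the sum of the Berry curvature term of Karplus and Luttinger, a side-jump term, and two skew-scattering terms, one of which comes from crossed impurity lines. This gives a rigorous derivation of the extrinsic anomalous Hall effect. We also show that near a parabolic band edge, scalar disorder multiplies the Berry curvature contribution of the carriers by the universal number $-(13-16\log 2)/30\simeq-0.064$.
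\end{abstract}

\section{Introduction}

In a ferromagnetic metal, an electric field drives a transverse current even when no magnetic field is applied. This is the anomalous Hall effect; see \cite{review} for a review. Karplus and Luttinger \cite{KL} explained it in 1954 by a property of the perfect crystal, now understood as the integral of the Berry curvature over the occupied states. Smit \cite{Smit} objected that a metal has no steady state without collisions, so that impurities cannot be ignored. Luttinger \cite{Lut} and Berger \cite{Berger} then found contributions that are caused by the disorder and yet do not vanish with it. They are called \emph{extrinsic}, as opposed to the \emph{intrinsic} term of \cite{KL}.

The question we address is the value of the Hall conductivity in the limit of weak Gaussian disorder. For a long time the accepted answer was the sum of the diagrams without crossings \cite{Sinitsyn,KST}. It adds two terms to the intrinsic one: the side jump, which is a displacement of the electron at each collision, and a skew scattering by pairs of impurities. In 2015, Ado, Dmitriev, Ostrovsky and Titov \cite{Ado} observed that some diagrams with one crossing, called X and $\Psi$, have the same order. These were evaluated for Weyl metals in \cite{ZC}, and found to vanish for independent disorder on each orbital in \cite{ALB}. All these works select terms in a formal series, with no bound on the remainder.

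The reason why the selection is delicate is the following. When the disorder has strength $\lambda$, the conductivity is of order $\lambda^{-2}$, and is given to that order by a linear Boltzmann equation. The Born collision kernel is symmetric, and so is the resulting tensor. The Hall conductivity is the antisymmetric part, and is of order one. To find it, one must control the kinetic limit with a relative error $o(\lambda^2)$. This is smaller than the first interference corrections, which must therefore be computed and not only estimated.

On the mathematical side, the Hall conductivity is well understood when the Fermi energy lies in a gap or in a region of localization \cite{BES,BGKS}, and for metals without disorder \cite{CFLS}. For weak disorder, the Boltzmann equation was derived in \cite{EY}, and diffusion beyond the kinetic time in \cite{ESY,BDH}. The recent preprint \cite{fixed} treats diffusion at fixed disorder. These works concern scalar models, which have no Hall effect. To our knowledge, no extrinsic term has been derived rigorously from a random Hamiltonian, and the Hall conductivity was not known to remain bounded in the kinetic limit.

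We prove here that it converges, and that the four terms above are the complete answer. We then compute them near a band edge, where the crossed term turns out to cancel about $94\%$ of the non-crossing result.

Our starting point is the approach of Black, Drogin and Hern\'andez \cite{BDH}. It combines $\ell^4$ bounds on the resolvent, the Gaussian Poincar\'e inequality, and self-consistent equations of the type introduced in \cite{EKYY}. The remainder in these equations is exactly of the size of the Hall effect, and the main step of our proof is to find its limit. We write it as a sum of covariances of local quantities, and show that these are governed by the first Born corrector, which is linear in the potential. This requires the convergence of the random Green's function in $\ell^4(\Zm^3)$, the endpoint space of the restriction theorem. No diagrammatic expansion is used.

The model and the scalings are described in section \ref{secmod}. Section \ref{secres} contains the limit of the conductivity, Theorem \ref{thm:main}, and its behavior at a band edge, Theorem \ref{thm:edge}. Both are proved in section \ref{secproofs}. Section \ref{secconc} lists what is left open.

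\section{The Mathematical Model}\label{secmod}

We consider on $\ell^2(\Zm^3;\mathbb C^N)$ the Hamiltonian
\[
H=H_0+\lambda V .
\]
The kernel of an operator $K$ consists of $N\times N$ blocks $K_{xy}$. A translation invariant operator is identified with its symbol by $K_{xy}=\int e^{ik\cdot(x-y)}K(k)\,dk$, where $dk$ is the Lebesgue measure of mass one on $(\Rm/2\pi\Zm)^3$. The symbol $h(k)$ of $H_0$ is a Hermitian trigonometric polynomial. The velocity $v_j=i[H,x_j]$ has symbol $\partial_jh$.

We work in a bounded open interval of energies $I$, on which we assume:
\begin{enumerate}
\item[(A1)] For each $k$, the matrix $h(k)$ has at most one eigenvalue in $I$, counted with multiplicity. When it exists we call it $\eps(k)$, and $\Pi(k)$ is its eigenprojection.
\item[(A2)] For $E\in I$, we have $\nabla\eps\ne0$ on the Fermi surface $\Sigma_E=\{\eps=E\}$, and the Gaussian curvature of $\Sigma_E$ does not vanish.
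\end{enumerate}
Nothing is assumed about the bands outside $I$. The Fermi surface carries the measure $d\mu=\delta(\eps(k)-E)\,dk$. The occupation of the states is a smoothed step,
\[
f(e)=\int_e^\infty g(E)\,dE,\qquad g\in C_c^\infty(I),\quad g\geq 0,\quad \int g=1,
\]
and $I_0\subset I$ is a compact interval containing the support of $g$.

Let $\tau(K)=\E\tr K_{00}$ be the trace per unit volume. Left and right multiplication by $H$ are commuting self-adjoint operators on the space of covariant operators with scalar product $\tau(K^*K')$, see \cite{BGKS,KLM}. If $\mathsf P$ is the spectral resolution of $H$, then
\[
\mathfrak m_{ij}(de,de')=\tau\big(v_i\mathsf P(de)v_j\mathsf P(de')\big)
\]
is therefore a complex measure, of total variation at most $N\|v_i\|\|v_j\|$. The linear response to a field switched on at the rate $\eta>0$ is given by the Kubo formula \cite{BES,BGKS},
\begin{equation}\label{kubo}
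\sigma_{ij}(\lambda,\eta)=-\iint\frac{f(e)-f(e')}{e-e'}\,\frac{\mathfrak m_{ij}(de,de')}{\eta+i(e-e')} ,
\end{equation}
in units where $\hbar$ and the charge equal one. The Hall conductivity is $\sigma^H=\frac12(\sigma_{12}-\sigma_{21})$.

\subsection{Scalings}

The time between collisions is of order $\lambda^{-2}$, and the field acts during a time $\eta^{-1}$. We set
\[
\eta=s\lambda^2 .
\]
A fixed $s>0$ is the kinetic regime. When $s\to0$ together with $\lambda$, the number of collisions tends to infinity. We call this the static regime; it is the one that corresponds to the formulas of the physics literature.

\paragraph{Some notations.} We write $\jp x=(1+|x|^2)^{1/2}$, and $P_x$ for the projection on the site $x$. For a matrix $A$, we set $\Re A=(A+A^*)/2$ and $\Im A=(A-A^*)/2i$. With $S=(h-\eps)^{-1}(1-\Pi)$ the reduced resolvent, we define for Hermitian $A$, $B$ the functions of $k$
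\[
A_\Pi=\tr(\Pi A),\qquad \omega(B,A)=\Im\tr(\Pi BSA)=-\omega(A,B).
\]
The kernel of $(H_0-E-i0)^{-1}$ is $R$, and $R^*_{xy}=(R_{yx})^*$. For a function $\varphi$ on $\Sigma_E$, we let
\[
\cJ[\varphi]_{xy}=2\pi\int e^{ik\cdot(x-y)}\varphi(k)\Pi(k)\,d\mu(k),\qquad\text{so that}\qquad R-R^*=i\cJ[1].
\]

\subsection{The random field}

The potential acts at each site by a Hermitian matrix $V_x$. These matrices are independent, identically distributed, centered and Gaussian. Equivalently,
\[
V_x=\sum_\alpha\xi_{x\alpha}Q_\alpha ,
\]
with finitely many Hermitian matrices $Q_\alpha$ and independent standard normal variables $\xi_{x\alpha}$. The disorder is \emph{scalar} when there is a single $Q_\alpha$, equal to the identity. The law of $V$ enters the results through
\[
\cC(A)=\sum_\alpha Q_\alpha AQ_\alpha,\qquad
\qf{A,B,C,D}=\sum_{y\in\Zm^3}\sum_{\alpha,\beta}\tr\big(Q_\alpha A_{0y}Q_\beta B_{y0}Q_\alpha C_{0y}Q_\beta D_{y0}\big).
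\]
The map $\cC$ preserves positivity, and $\tr(A\,\cC(B))=\tr(\cC(A)B)$.

\section{Main Results}\label{secres}

\subsection{The weak disorder limit}

For a function $\ell$ on $\Sigma_E$, define
\[
\cK\ell(k)=2\pi\int\big(\ell(k)-\ell(k')\big)\,\cC(\Pi(k'))\,d\mu(k'),\qquad \cL\ell=(\cK\ell)_\Pi .
\]
Here $\cL$ is the Boltzmann collision operator, and $\cK$ is a matrix-valued version of it. The kernel $\tr(\Pi(k)\cC(\Pi(k')))$ is symmetric and nonnegative, so $\cL\geq0$ on $L^2(\mu)$. For $s>0$, the vector mean free path is the solution of
\begin{equation}\label{boltz}
(s+\cL)\ell_j=\partial_j\eps .
\end{equation}
We set $J_j=\cJ[\ell_j]$ and
\begin{equation}\label{defX}
\cX_{ij}=\qf{R,R,J_j,J_i}+\qf{R,J_j,R^*,J_i}+\qf{J_j,R^*,R^*,J_i}.
\end{equation}
These sums converge absolutely, since each kernel is $O(\jp y^{-1})$ by Proposition \ref{propM} below. With $\Pi_E(k)$ the spectral projection of $h(k)$ on $(-\infty,E)$, we introduce
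\begin{align*}
\sigma^{\rm int}&=-i\int\tr\big(\Pi_E[\partial_1\Pi_E,\partial_2\Pi_E]\big)\,dk,&
\sigma^{\rm sj}&=-\int\big(\omega(v_1,\cK\ell_2)-\omega(v_2,\cK\ell_1)\big)\,d\mu,\\
\sigma^{\rm sk}&=\int\omega(\cK\ell_1,\cK\ell_2)\,d\mu,&
\sigma^{\times}&=\frac1{4\pi}(\cX_{12}-\cX_{21}).
\end{align*}
The first integral is over the complement of $\Sigma_E$. Finally,
\[
\sigma(E,s)=\sigma^{\rm int}+\sigma^{\rm sj}+\sigma^{\rm sk}+\sigma^\times .
\]

\begin{theorem}\label{thm:main}
Assume (A1)--(A2). There is an absolute constant $\kappa>0$ such that, for every $s_1>0$,
\begin{equation}\label{main}
\lim_{\lambda\to0}\ \sup_{\lambda^\kappa\le s\le s_1}\Big|\sigma^H(\lambda,s\lambda^2)-\int g(E)\,\sigma(E,s)\,dE\Big|=0 .
\end{equation}
Suppose in addition that, for $E\in I_0$, the surface $\Sigma_E$ is connected and $\tr(\Pi\,\cC(\Pi))>0$ on it. Then \eqref{boltz} with $s=0$ has a unique solution with $\int\ell_j\,d\mu=0$, which defines $\sigma(E,0)$, and
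\begin{equation}\label{static}
\lim_{\lambda\to0}\sigma^H(\lambda,\lambda^{2+\kappa'})=\int g(E)\,\sigma(E,0)\,dE\qquad\text{for all }0<\kappa'\le\kappa .
\end{equation}
\end{theorem}

The term $\sigma^{\rm int}$ is that of Karplus and Luttinger. The side jump $\sigma^{\rm sj}$ and the skew scattering $\sigma^{\rm sk}$ complete the non-crossing approximation. In \eqref{defX}, the middle term is the X diagram of \cite{Ado} and the other two are the $\Psi$ diagrams. When $s=0$, multiplying all the $Q_\alpha$ by $c$ divides $\ell_j$ by $c^2$ and leaves the four terms unchanged. The static limit therefore depends on the type of disorder but not on its strength. The condition $\tr(\Pi\,\cC(\Pi))>0$ always holds for scalar disorder.

\subsection{The band edge limit}

We now evaluate the four terms for a small pocket of electrons. We assume:
\begin{enumerate}
\item[(A3)] $E_0$ is a simple eigenvalue of $h(k_0)$, and is not an eigenvalue of $h(k)$ for $k\neq k_0$. The corresponding branch $\eps$ has a nondegenerate minimum at $k_0$.
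\end{enumerate}
Then (A1)--(A2) hold on some interval $(E_0,E_0+\delta)$, and $\Sigma_E$ is a small convex surface. Let $n$ be the $dk$-measure of the region it encloses, that is, the density of carriers. We set
\[
\Omega=i\tr\big(\Pi[\partial_1\Pi,\partial_2\Pi]\big)(k_0),\qquad \gamma=2\pi\mu(\Sigma_E),\qquad\theta=\frac\gamma{s+\gamma}.
\]

\begin{theorem}\label{thm:edge}
Assume (A3), and let the disorder be scalar. As $E\downarrow E_0$, uniformly in $s\ge0$,
\begin{align*}
\sigma^{\rm int}(E)-\sigma^{\rm int}(E_0)&=-n\Omega+o(n),& \sigma^{\rm sj}&=2\theta\, n\Omega+o(n),\\
\sigma^{\rm sk}&=o(n),& \sigma^\times&=-\frac{17+16\log2}{30}\,\theta^2\,n\Omega+o(n).
\end{align*}
In particular,
\[
\sigma(E,0)-\sigma^{\rm int}(E_0)=\frac{13-16\log2}{30}\,n\Omega+o(n).
\]
\end{theorem}

The carriers thus contribute $-n\Omega$ in the perfect crystal. The non-crossing approximation gives $+n\Omega$ in the static regime, a reversal of sign known from the work of Nozi\`eres and Lewiner \cite{NL}. The true value is $0.0636\ldots\times n\Omega$, whatever the effective mass tensor. For comparison, in the formal two-dimensional result \cite[Eq.~(4)]{Ado}, the term of order $n$ vanishes.

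\subsection{Examples}

With the Pauli matrices $\mathsf s_j$, let
\[
h(k)=\mathsf s_1\sin k_1+\mathsf s_2\sin k_2+\mathsf s_3(4-\cos k_1-\cos k_2-\cos k_3).
\]
Then (A3) holds with $k_0=0$, $E_0=1$ and $\Omega=-1/2$. The coefficient of $\mathsf s_3$ is positive, so the lower band has no Chern number and $\sigma^{\rm int}(E_0)=0$. Take scalar disorder and $g$ supported slightly above $E_0$. The limit \eqref{static} then has the opposite sign to the Karplus--Luttinger value, and it differs from the non-crossing value.

Suppose instead that each $Q_\alpha$ has rank one, as for independent potentials on the orbitals. The summand of $\qf{A,B,C,D}$ is then a constant times a product of scalars $A_{ab}B_{ba}C_{ab}D_{ba}$, with $a=(0,\alpha)$ and $b=(y,\beta)$. The middle term of \eqref{defX} is symmetric in $i,j$. So are the other two, by exchanging $a$ and $b$. Hence $\sigma^\times=0$, as found in \cite{ALB}, and Theorem \ref{thm:main} shows that the non-crossing approximation is exact in this case.

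\section{Proofs of the main results}\label{secproofs}

Until section \ref{secedge}, we take $E\in I_0$, $\lambda^\kappa\le s\le s_1$ and $\lambda$ small, and we set
\[
z=E+i\eta/2,\qquad G=(H-z)^{-1}.
\]
For a deterministic $Y>0$, we write $X\prec Y$ or $X=O_\prec(Y)$ if there is an absolute constant $C_0$ such that, for all $p\ge1$ and $\delta>0$,
\[
(\E|X|^p)^{1/p}\le C_{p,\delta}\,s^{-C_0}\lambda^{-\delta}\,Y .
\]
The bound is uniform in $E$, $s$ and the lattice sites involved. Only finitely many exponents $C_0$ occur, and they do not depend on $\kappa\le1/2$. We choose $\kappa$ so small that each deterministic error $O_\prec(\lambda^{c})$, $c>0$, met below tends to zero. By H\"older's inequality, such bounds can be multiplied. Taking $p$ large, they also pass to a maximum over $O(\lambda^{-9})$ sites.

A \emph{vertex} is a symbol of the form $C$ or $v_j+C$, where $C\prec1$ is a deterministic Hermitian matrix independent of $k$.

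\subsection{The Green's function of the effective medium}

\begin{proposition}\label{propM}
Let $m\prec1$ be a deterministic matrix with $\Im m\ge0$, and set
\[
M=(H_0-z-\lambda^2m)^{-1},\qquad\nu=2\Im m,\qquad\Gamma_m=s+\nu_\Pi .
\]
Let $A$, $B$ be vertices, and let $q(B,A)=\tau(BMAM^*)$.
\begin{enumerate}
\item[(a)] We have $|R_{x0}|\le C\jp x^{-1}$ and $M_{x0}\prec\jp x^{-1}$. For some fixed $l$, $|\cJ[\varphi]_{x0}|\le C\|\varphi\|_{C^l}\jp x^{-1}$.
\item[(b)] Up to errors $O_\prec(\lambda^2\jp{x-y})$ in the entry $(x,y)$,
\[
M=R,\qquad \lambda^2MAM^*=\lambda^2M^*AM=\cJ\Big[\frac{A_\Pi}{\Gamma_m}\Big],\qquad \lambda^4MAM^*BM=i\cJ\Big[\frac{A_\Pi B_\Pi}{\Gamma_m^2}\Big].
\]
\item[(c)] We have
\[
\frac{q(B,A)-q(A,B)}{4\pi}=\int\omega\Big(B-\frac{B_\Pi}{\Gamma_m}\nu,\ A-\frac{A_\Pi}{\Gamma_m}\nu\Big)\,d\mu+O_\prec(\lambda^2).
\]
\end{enumerate}
\end{proposition}

We give the proof in section \ref{secpropM}. Although $q$ is of order $\lambda^{-2}$, part (c) only requires $m$, $A$ and $B$ to leading order. Unless stated otherwise, we take
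\[
m=\cC(\E G_{00}).
\]
Then $\Im m\geq0$, and $m\prec1$ is part of Lemma \ref{lemchain} below. We also set
\[
\nu_0=\cC(\cJ[1]_{00}),\qquad\Gamma=s+(\nu_0)_\Pi,\qquad w_j=v_j+\cC((J_j)_{00}).
\]
Equation \eqref{boltz} and the definition of $\cK$ then read
\begin{equation}\label{wj}
(w_j)_\Pi=\Gamma\ell_j,\qquad w_j-\ell_j\nu_0=v_j-\cK\ell_j .
\end{equation}
Since $\|\ell_j\|_{L^2(\mu)}\le C/s$ and $\Gamma\ge s$, the first identity gives $\|\ell_j\|_{C^l}\prec1$.

\subsection{Error estimates}

A \emph{chain of length} $n\le3$ is a product of $n$ factors taken from $\{G,G^*,M,M^*\}$, separated by vertices. The adjoint of a chain is a chain, and the law of its kernel is translation invariant. Bounds on the column at $0$ therefore apply to every row and column.

The operators $G^{-1}$ and $M^{-1}$ have imaginary part at most $-\eta/2$. Conjugation by $e^{c\eta|x-y|}$ changes $H_0$ by $O(c\eta)$ and leaves on-site terms unchanged. For $c$ small, this gives the Combes--Thomas bound
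\begin{equation}\label{CT}
\|e^{c\eta|\cdot-y|}Ke^{-c\eta|\cdot-y|}\|\le C/\eta,\qquad K\in\{G,G^*,M,M^*\},
\end{equation}
for every realization of the potential. With $\partial_{y\beta}=\partial/\partial\xi_{y\beta}$, we have $\partial_{y\beta}G=-\lambda GP_yQ_\beta G$, and likewise for $G^*$. Hence, for a chain $K$ of length $n$,
\begin{equation}\label{cut}
\partial_{y\beta}K_{xx'}=-\lambda\sum_{(K',K'')}K'_{xy}Q_\beta K''_{yx'} .
\end{equation}
The sum has one term for each factor $G$ or $G^*$. We call the pairs $(K',K'')$ the \emph{cuts} of $K$. They are chains whose lengths add up to $n+1$.

We use Gaussian integration by parts, $\E\xi_aF=\E\partial_aF$, and the inequalities of Poincar\'e and Meyer:
\begin{align}
\E|F-\E F|^p&\le C_p\,\E\Big(\sum_a|\partial_aF|^2\Big)^{p/2},\qquad p\geq 2,\label{poincare}\\
\E\Big|\sum_a(\xi_au_a-\partial_au_a)\Big|^4&\le C\,\E\Big(\sum_a|u_a|^2+\sum_{a,b}|\partial_bu_a|^2\Big)^2 .\label{meyer}
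\end{align}
See \cite[Section 1.5]{Nualart}. They apply to entries of chains, since these and their derivatives obey deterministic exponential bounds by \eqref{CT}.

The first lemma is a version for chains of the a priori estimates of \cite{BDH}.

\begin{lemma}\label{lemchain}
We have $m\prec1$, and every chain $K$ of length $n$ satisfies
\[
\|K_{\cdot0}\|_{\ell^2}\prec\lambda^{1-2n},\qquad\|K_{\cdot0}\|_{\ell^4}\prec\lambda^{2-2n},\qquad K_{xy}-\E K_{xy}\prec\lambda^{3-2n}.
\]
\end{lemma}

For $K=G$, interpolation between the first and last bounds gives no smallness of the fluctuations in $\ell^4$. The next lemma provides it.

\begin{lemma}\label{leml4}
We have $\E\sum_y|G_{y0}-R_{y0}|^4\prec\lambda$.
\end{lemma}

Both lemmas are proved in the next two subsections. We first use Lemma \ref{lemchain} to find the averages of the chains we need.

Let $\cD(K)$ be the block diagonal operator with blocks $\cC(K_{xx}-\E K_{xx})$. We start from $G=M-M(\lambda V+\lambda^2m)G$ and integrate by parts in $V$. This gives
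\begin{equation}\label{dyson}
\E G=M+\lambda^2M\,\E[\cD(G)G],\qquad\E G^*=M^*+\lambda^2M^*\E[\cD(G^*)G^*],
\end{equation}
the second identity being obtained in the same way from $G^*$. Define the vertex
\[
A_j=v_j+\lambda^2\cC\big(\E(Gv_jG^*)_{00}\big).
\]
If we multiply by $v_jG^*$ before integrating by parts, we find
\[
\E\,Gv_jG^*=MA_j\,\E G^*+\lambda^2M\,\E\big[\cD(G)Gv_jG^*+\cD(Gv_jG^*)G^*\big].
\]
Together with \eqref{dyson}, this yields
\begin{equation}\label{BS}
\begin{gathered}
\E\,Gv_jG^*=MA_jM^*+\cE_j,\\
\cE_j=\lambda^2\,\E\big[MA_jM^*\cD(G^*)G^*+M\cD(G)Gv_jG^*+M\cD(Gv_jG^*)G^*\big].
\end{gathered}
\end{equation}
We will test \eqref{BS} against the solution $B_i$ of the adjoint equation
\begin{equation}\label{defB}
B_i=v_i+\lambda^2\cC\big((M^*B_iM)_{00}\big).
\end{equation}
We write $K\lto\mathsf K$ when $K_{xy}-\mathsf K_{xy}\prec\lambda\jp{x-y}$.

\begin{lemma}\label{lemlim}
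Equation \eqref{defB} has a solution $B_i$ which is a vertex, and
\[
\nu=\nu_0+O_\prec(\lambda),\qquad A_j=w_j+O_\prec(\lambda),\qquad B_j=w_j+O_\prec(\lambda).
\]
Moreover, with $Z=\cJ[\ell_i\ell_j]$,
\begin{equation}\label{list}
\begin{aligned}
G&\lto R,&\qquad\lambda^2Gv_jG^*&\lto J_j,&\qquad\lambda^4Gv_jG^*B_iM&\lto iZ,\\
G^*&\lto R^*,&\lambda^2G^*B_iM&\lto J_i,&\lambda^4G^*B_iMA_jM^*&\lto-iZ .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $K_1,K_2,K_3$ be chains of lengths $n_1,n_2,n_3$, with $K_1$ deterministic. By the Cauchy--Schwarz inequality and Lemma \ref{lemchain},
\begin{equation}\label{crude}
\lambda^2\,\E\big(K_1\cD(K_2)K_3\big)_{xy}\prec\lambda^{2}\lambda^{1-2n_1}\lambda^{3-2n_2}\lambda^{1-2n_3}=\lambda^{7-2(n_1+n_2+n_3)} .
\end{equation}
Thus the entries of $\E G-M$ and of $\lambda^2\cE_j$ are $O_\prec(\lambda)$. Proposition \ref{propM}(b) gives $m=\cC(R_{00})+O_\prec(\lambda)$. Hence $\nu=\nu_0+O_\prec(\lambda)$ and $\Gamma_m=\Gamma+O_\prec(\lambda)$.

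Let $\cQ(A)=\cC(\cJ[A_\Pi/\Gamma]_{00})$. By \eqref{wj}, $w_j=v_j+\cQ(w_j)$. On constant Hermitian matrices, $1-\cQ$ has an inverse of norm at most $C/s$. Indeed, if $A-\cQ(A)=D$, then $\varphi=A_\Pi/\Gamma$ solves $(s+\cL)\varphi=D_\Pi$, and $A=D+\cC(\cJ[\varphi]_{00})$.

The entry $(0,0)$ of \eqref{BS} gives $A_j=v_j+\cQ(A_j)+O_\prec(\lambda)$, and therefore $A_j=w_j+O_\prec(\lambda)$. The linear map $B\mapsto\lambda^2\cC((M^*BM)_{00})$ differs from $\cQ$ by $O_\prec(\lambda)$. So \eqref{defB} is solvable, and $B_j=w_j+O_\prec(\lambda)$.

By Lemma \ref{lemchain}, each entry of a kernel in \eqref{list} is within $O_\prec(\lambda)$ of its mean. We compute the mean by multiplying \eqref{dyson} or \eqref{BS} on the right by the deterministic factors. The remainders are $O_\prec(\lambda)$ by \eqref{crude}. The main terms are given by Proposition \ref{propM}(b), its adjoint, and \eqref{wj}.
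\end{proof}

\subsection{Proof of Lemma \ref{lemchain}}

Let $W=|H_0-E-i\lambda^2|^{-1/2}$. We claim that
\begin{equation}\label{W}
\|W\|\le\lambda^{-1},\qquad\|WP_0\|\le\|W\|_{\ell^2\to\ell^4}\prec1 .
\end{equation}
Only the last bound needs a proof. Under (A2), the Stein--Tomas theorem \cite{Stein} bounds the $L^4(\Rm^3)$ norm of $\int e^{ik\cdot x}\varphi\,d\mu$ by $C\|\varphi\|_{L^2(\mu)}$ on each chart of a Fermi surface, locally uniformly in the energy. The same bound holds in $\ell^4(\Zm^3)$, because this function is band-limited.

Fix $\chi\in C_c^\infty(I;[0,1])$ equal to one near $I_0$. The coarea formula and the Cauchy--Schwarz inequality give
\[
\|\chi(H_0)W\|_{\ell^2\to\ell^4}^2\le C\int\frac{\chi(e)^2\,de}{|e-E-i\lambda^2|}\le C|\log\lambda| .
\]
Since $(1-\chi(H_0))W$ is uniformly bounded on $\ell^2$, \eqref{W} follows.

Let $\Lambda=\{|x|\le\lambda^{-3}\}$. Denote by $G^\Lambda$ and $K^\Lambda$ the operators obtained by replacing $V$ with $V1_\Lambda$, keeping $M$ and the vertices unchanged. The resolvent identity and \eqref{CT} give
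\[
\|(K-K^\Lambda)P_0\|\le\lambda^{-C}\sup_{x\notin\Lambda}|V_x|e^{-c\eta|x|} .
\]
Since $\eta\ge\lambda^{5/2}$, all moments of the right-hand side are smaller than any power of $\lambda$.

We next use a square root cancellation that goes back to \cite{Bourgain,SSW}. Fix a small $\delta>0$. Let $\eta_0=\lambda^{2-\delta}$, $W_0=|H_0-E-i\eta_0|^{-1/2}$, and
\[
Y=\lambda W_0V1_\Lambda W_0=\sum_{x\in\Lambda,\,\alpha}\xi_{x\alpha}Y_{x\alpha},\qquad Y_{x\alpha}=\lambda W_0P_xQ_\alpha W_0 .
\]
These self-adjoint operators act on a fixed space of dimension at most $N|\Lambda|$, and
\[
\varsigma^2:=\Big\|\sum Y_{x\alpha}^2\Big\|\le C\lambda^2\|W_0\|^2|(W_0^2)_{00}|\le C\lambda^\delta|\log\lambda| .
\]
By \cite[Theorem 4.1]{Tropp}, $\mathbb P(\|Y\|\ge t)\le2N|\Lambda|e^{-t^2/2\varsigma^2}$. Hence $\|Y\|\le1/2$ outside an event of probability smaller than any power of $\lambda$.

The operator $U=W_0(H_0-E-i\eta_0)W_0$ is unitary, and when $\|Y\|\le 1/2$,
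\[
G_0:=(H_0+\lambda V1_\Lambda-E-i\eta_0)^{-1}=W_0(U+Y)^{-1}W_0 .
\]
With $D=i(\eta/2-\eta_0)$, we have
\begin{equation}\label{second}
G^\Lambda=G_0+G_0DG_0+G_0DG^\Lambda DG_0 .
\end{equation}
It follows that $\|W_0^{-1}G^\Lambda W_0^{-1}\|\le C\eta_0/\eta=C\lambda^{-\delta}/s$. On the exceptional event we use $\|G^\Lambda\|\le2/\eta$. As $\|W^{-1}W_0\|\le1$ and $\delta$ is arbitrary,
\[
\|W^{-1}G^\Lambda W^{-1}\|\prec1 .
\]
By \eqref{W}, this implies $G_{00}\prec1$, and so $m\prec1$. We now write \eqref{second} for $M$, with $G_0=(H_0-E-i\lambda^2)^{-1}$ and $D=\lambda^2m+i(\eta/2-\lambda^2)\prec\lambda^2$. This gives $\|W^{-1}MW^{-1}\|\prec1$.

Consequently $K^\Lambda=W\tilde KW$ with $\|\tilde K\|\prec\lambda^{2-2n}$, and the first two bounds of the lemma follow from \eqref{W}. For the third, \eqref{cut} gives
\[
\Big(\sum_{y,\beta}|\partial_{y\beta}K_{xx'}|^2\Big)^{1/2}\le C\lambda\sum_{(K',K'')}\|K'_{x\cdot}\|_{\ell^4}\|K''_{\cdot x'}\|_{\ell^4}\prec\lambda^{3-2n},
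\]
and we apply \eqref{poincare}.\qed

\subsection{Proof of Lemma \ref{leml4}}

We use Proposition \ref{propM}(b) for $|y|\le\lambda^{-1}$, and (a) for $|y|>\lambda^{-1}$. This gives $\sum_y|M_{y0}-R_{y0}|^4\prec\lambda$. It remains to compare $G$ and $M$. The resolvent identity can be written
\begin{equation}\label{split}
(G-M)_{y0}=-\lambda N_y+\lambda^2(M\cD(G)G)_{y0},
\end{equation}
where
\[
N_y=\sum_{x,\alpha}(\xi_{x\alpha}u_{x\alpha}-\partial_{x\alpha}u_{x\alpha}),\qquad u_{x\alpha}=M_{yx}Q_\alpha G_{x0}.
\]
In a sum weighted by $|G_{x0}|^2$, the sites $x\notin\Lambda$ are negligible by \eqref{CT}, and on $\Lambda$ we can bound the other factor by its maximum. Lemma \ref{lemchain} thus gives $\|\cD(G)GP_0\|\prec\lambda\cdot\lambda^{-1}=1$. The factorization of $M$ through $W$ gives $\|M\|_{\ell^2\to\ell^4}\prec\lambda^{-1}$. The last term of \eqref{split} is therefore $O_\prec(\lambda)$ in $\ell^4$.

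For the other term, set
\[
b(x)=|M_{x0}|^2,\qquad a(x)=|G_{x0}|^2+\lambda^2\sum_{x'}|G_{xx'}|^2|G_{x'0}|^2 .
\]
Inequality \eqref{meyer} gives $\E|N_y|^4\le C\,\E\,(b*a)(y)^2$. By Minkowski's inequality, the remark above and Lemma \ref{lemchain}, we have $\|a\|_{\ell^1}\prec\lambda^{-2}$ and $\|a\|_{\ell^2}\prec1$. Hence
\[
\|a\|_{\ell^{6/5}}\le\|a\|_{\ell^1}^{2/3}\|a\|_{\ell^2}^{1/3}\prec\lambda^{-4/3}.
\]
Proposition \ref{propM}(a) and \eqref{CT} give $\|b\|_{\ell^{3/2}}\prec1$. By Young's inequality,
\[
\E\sum_y|\lambda N_y|^4\le C\lambda^4\|b\|_{\ell^{3/2}}^2\,\E\|a\|_{\ell^{6/5}}^2\prec\lambda^{4/3},
\]
and the lemma follows.\qed

\subsection{Asymptotics of the conductivity}

The next lemma computes the covariances that make up $\cE_j$. We normalize a chain of length $n$ by the factor $\lambda^{2n-2}$, as in \eqref{list}. Formula \eqref{cut} is unchanged for normalized chains, and the cuts of a chain of \eqref{list} are again made of chains of \eqref{list}. We write $\mathsf K$ for the limit of such a chain $K$. Then
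\begin{equation}\label{three}
\|K_{\cdot0}\|_{\ell^4}\prec1,\qquad\mathsf K_{y0}\prec\jp y^{-1},\qquad K_{y0}-\mathsf K_{y0}\prec\lambda\jp y .
\end{equation}

\begin{lemma}\label{lemcov}
Let $K$ be $G$, $G^*$ or $\lambda^2Gv_jG^*$, and let $L$ be any chain of \eqref{list}. Then
\[
\lambda^{-2}\tau(\cD(K)L)=\sum_{(K',K'')}\sum_{(L',L'')}\qf{\mathsf K',\mathsf K'',\mathsf L',\mathsf L''}+O_\prec(\lambda^{1/12}).
\]
\end{lemma}

\begin{proof}
Let $c_{y\beta}=\sum_{(K',K'')}\mathsf K'_{0y}Q_\beta\mathsf K''_{y0}$, so that $c_{y\beta}\prec\jp y^{-2}$. We first show that the fluctuation of $K_{00}$ is a Gaussian corrector plus a smaller term:
\begin{equation}\label{corrector}
K_{00}-\E K_{00}=-\lambda\sum_{y,\beta}\xi_{y\beta}c_{y\beta}+\Delta,\qquad\E|\Delta|^2\prec\lambda^{2+1/6}.
\end{equation}
By \eqref{poincare} and \eqref{cut}, it suffices to prove for each cut that
\[
\sum_y\E|K'_{0y}Q_\beta K''_{y0}-\mathsf K'_{0y}Q_\beta\mathsf K''_{y0}|^2\prec\lambda^{1/6}.
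\]
For our three choices of $K$, one member of each cut is $G$ or $G^*$. Say it is $K'$; the other case is symmetric. Lemma \ref{leml4} and the Cauchy--Schwarz inequality give
\[
\sum_y\E|K'_{0y}-\mathsf K'_{0y}|^2|K''_{y0}|^2\prec\lambda^{1/2}.
\]
In the remaining term we split the sum at $|y|=\lambda^{-1/3}$ and use \eqref{three}:
\[
\sum_y|\mathsf K'_{0y}|^2\,\E|K''_{y0}-\mathsf K''_{y0}|^2\prec\sum_{|y|\le\lambda^{-1/3}}\lambda^2+\Big(\sum_{|y|>\lambda^{-1/3}}\jp y^{-4}\Big)^{1/2}\prec\lambda^{1/6}.
\]
This proves \eqref{corrector}.

Now $\tau(\cD(K)L)=\E\tr(\cC(K_{00}-\E K_{00})L_{00})$. Since $\E\Delta=0$ and $L_{00}-\E L_{00}\prec\lambda$, the term $\Delta$ contributes $O_\prec(\lambda^{2+1/12})$. After an integration by parts, the corrector contributes
\[
\lambda^2\sum_{y,\beta}\sum_{(L',L'')}\E\tr\big(\cC(c_{y\beta})L'_{0y}Q_\beta L''_{y0}\big).
\]
By \eqref{three} and H\"older's inequality, replacing $L'$, $L''$ with their limits changes the double sum by
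\[
O_\prec\Big(\sum_{|y|\le\lambda^{-1/3}}\lambda\jp y^{-1}+\Big(\sum_{|y|>\lambda^{-1/3}}\jp y^{-4}\Big)^{1/2}\Big)=O_\prec(\lambda^{1/6}).\qedhere
\]
\end{proof}

We also need to express \eqref{kubo} through resolvents. Let
\[
F_{ij}=\tau(v_iGv_jG^*),\qquad F^H(\lambda,\eta,E)=\frac{F_{12}-F_{21}}{4\pi}.
\]
The following form of the decomposition of St\v reda \cite{Streda} is proved in section \ref{secstreda}.

\begin{lemma}\label{lemstreda}
As $(\lambda,\eta)\to(0,0)$,
\[
\sigma^H(\lambda,\eta)=\int g(E)\big(\sigma^{\rm int}(E)+F^H(\lambda,\eta,E)-F^H(0,\eta,E)\big)\,dE+o(1).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We multiply \eqref{BS} by $B_i$ and apply $\tau$. By the definitions of $A_j$ and $B_i$, and the symmetry of $\cC$,
\[
\tau\big((B_i-v_i)Gv_jG^*\big)=\lambda^2\tr\big(\cC((M^*B_iM)_{00})\,\E(Gv_jG^*)_{00}\big)=q(B_i,A_j-v_j).
\]
These two terms cancel, and we are left with the exact identity
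\begin{equation}\label{exact}
F_{ij}=q(B_i,v_j)+\tau(B_i\cE_j).
\end{equation}

Consider the first term. The quantity
\[
q(B_i,B_j-v_j)=\lambda^2\tr\big((M^*B_iM)_{00}\,\cC((M^*B_jM)_{00})\big)
\]
is symmetric in $i,j$. So $q(B_i,v_j)$ and $q(B_i,B_j)$ have the same antisymmetric part. Proposition \ref{propM}(c), Lemma \ref{lemlim} and \eqref{wj} give
\begin{equation}\label{ladder}
\frac{q(B_1,v_2)-q(B_2,v_1)}{4\pi}=\int\omega(v_1-\cK\ell_1,v_2-\cK\ell_2)\,d\mu+O_\prec(\lambda).
\end{equation}

For the second term of \eqref{exact}, the cyclicity of $\tau$ gives
\begin{multline*}
\lambda^2\tau(B_i\cE_j)=\tau\big(\cD(G^*)\,\lambda^4G^*B_iMA_jM^*\big)+\tau\big(\cD(G)\,\lambda^4Gv_jG^*B_iM\big)\\
+\tau\big(\cD(\lambda^2Gv_jG^*)\,\lambda^2G^*B_iM\big).
\end{multline*}
We apply Lemma \ref{lemcov} to the three traces. After division by $\lambda^2$, their main terms are respectively
\[
-i\qf{R^*,R^*,R^*,Z},\qquad i\qf{R,R,R,Z}+\qf{R,R,J_j,J_i},\qquad\qf{R,J_j,R^*,J_i}+\qf{J_j,R^*,R^*,J_i}.
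\]
Since $Z=\cJ[\ell_i\ell_j]$ is symmetric in the two indices,
\begin{equation}\label{crossed}
\frac{\tau(B_1\cE_2)-\tau(B_2\cE_1)}{4\pi}=\sigma^\times+O_\prec(\lambda^{1/12}).
\end{equation}

Finally, Proposition \ref{propM}(c) with $m=0$ gives $F^H(0,\eta,E)=\int\omega(v_1,v_2)\,d\mu+O_\prec(\lambda^2)$. Subtracting this from the sum of \eqref{ladder} and \eqref{crossed}, we get
\[
F^H(\lambda,\eta,E)-F^H(0,\eta,E)=\sigma^{\rm sj}+\sigma^{\rm sk}+\sigma^\times+O_\prec(\lambda^{1/12}).
\]
With Lemma \ref{lemstreda}, this proves \eqref{main}.

Under the additional hypotheses, the collision kernel is bounded below near the diagonal of a connected surface. The null space of $\cL$ then consists of the constants. As $\cL$ is a finite rank perturbation of a positive function, it has a spectral gap, which is uniform in $E\in I_0$ by compactness. Moreover $\int\partial_j\eps\,d\mu=0$. Indeed, if $\psi'\in C_c^\infty(I)$, then
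\[
\int\psi'(\eps)\,\partial_j\eps\,dk=\int\partial_j\tr\psi(h)\,dk=0 .
\]
Hence $\ell_j$ converges in $L^2(\mu)$, as $s\to0$, to the solution of mean zero of $\cL\ell_j=\partial_j\eps$. By \eqref{wj} the convergence holds in $C^l$, uniformly in $E$. Proposition \ref{propM}(a) then shows that $\sigma(E,s)\to\sigma(E,0)$ uniformly on $I_0$, and \eqref{static} follows from \eqref{main}.
\end{proof}

\subsection{Proof of Proposition \ref{propM}}\label{secpropM}

We write $\chi$ for $\chi(\eps(k))$, extended by zero, with $\chi$ as in the proof of Lemma \ref{lemchain}. On its support, $\eps$ is a simple and uniformly isolated eigenvalue of $h$. So $h-\lambda^2m$ has a simple eigenvalue $\eps-\lambda^2\phi$ nearby, with Riesz projection $\tilde\Pi$, and
\begin{equation}\label{pert}
\phi=\tr(\Pi m)+O_\prec(\lambda^2),\qquad\tilde\Pi=\Pi+\lambda^2(Sm\Pi+\Pi mS)+O_\prec(\lambda^4).
\end{equation}
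The symbol of $M$ is
\begin{equation}\label{decM}
M=\chi r\tilde\Pi+T,\qquad r=\frac1{\eps-z-\lambda^2\phi},\qquad T=T_0+O_\prec(\lambda^2).
\end{equation}
Here $T_0=(h-E)^{-1}-\chi\Pi/(\eps-E)$ extends to a smooth Hermitian symbol, equal to $S$ on $\Sigma_E$. The expansions hold in $C^l$ for fixed $l$. Eigenvalues lie in the numerical range, so $\Im\phi\ge0$, and
\begin{equation}\label{rbound}
r\prec\frac1{|\eps-E|+\lambda^2},\qquad\int\chi|r|^n\,dk\prec\lambda^{2-2n}\quad(n=1,2,3).
\end{equation}
The flow of $\nabla\eps/|\nabla\eps|^2$ gives coordinates $(e,\vartheta)$ on the support of $\chi$, with $e=\eps(k)$ and $\vartheta\in\Sigma_E$.

\paragraph{Decay of the kernels.} The bound on $\cJ[\varphi]$ is the stationary phase estimate for a surface of nonzero curvature \cite[Chapter VIII]{Stein}. The kernels of $T$ and $T_0$ decay rapidly. The derivatives of $r$ in $\vartheta$ obey the same bound as $r$, because $\lambda^2r\prec1$. Stationary phase on each level surface thus bounds the kernel of $\chi r\tilde\Pi$ by
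\[
O_\prec\Big(\jp x^{-1}\int\frac{\chi(e)\,de}{|e-E|+\lambda^2}\Big)=O_\prec(\jp x^{-1}).
\]
For $R$, we write locally $\eps-E=c(k)(k_3-\psi(k_1,k_2))$ with $c\ne0$, after relabeling the axes. We integrate first in $k_3$. For smooth compactly supported $a$, the Fourier transform of $a(t)/(t\mp i0)$ is bounded by $C\|\hat a\|_{L^1}$. What remains is therefore the Fourier transform of a density on $\Sigma_E$ whose derivatives are bounded uniformly in $x$. This proves (a).

\paragraph{Leading order.} For a Lipschitz function $a$ supported in the support of $\chi$, we claim that
\begin{equation}\label{scalar}
\int ar\,dk=\int\frac{a\,dk}{\eps-E-i0},\quad\lambda^2\!\int a|r|^2dk=2\pi\!\int\frac a{\Gamma_m}d\mu,\quad\lambda^4\!\int ar|r|^2dk=2\pi i\!\int\frac a{\Gamma_m^2}d\mu,
\end{equation}
up to errors $O_\prec(\lambda^2\|a\|_{\rm Lip})$.

To see this, replace $\phi(e,\vartheta)$ by the value of $\tr(\Pi m)$ at $(E,\vartheta)$. This changes $r$ by $O_\prec(\lambda^2/(|e-E|+\lambda^2))$, which is an admissible error. For fixed $\vartheta$ we then have $r=1/(e-\zeta)$, with $\zeta-E\prec\lambda^2$ and $\Im\zeta=\lambda^2\Gamma_m/2$. The Cauchy transform of a compactly supported Lipschitz function has modulus of continuity $Ct|\log t|$ in the closed upper half-plane. This gives the first formula. In the other two, we freeze $a$ and the Jacobian at $e=E$ and extend the integral to $e\in\Rm$. The errors are admissible by \eqref{rbound}, and we conclude with
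\[
\int\frac{de}{|e-\zeta|^2}=\frac\pi{\Im\zeta},\qquad\int\frac{de}{(e-\zeta)|e-\zeta|^2}=\frac{i\pi}{2(\Im\zeta)^2}.
\]

Now insert \eqref{decM} in the products of (b), and use $\Pi A\Pi=A_\Pi\Pi$. In the products of two or three resolvents, the terms containing $T$ or $\tilde\Pi-\Pi$ are $O_\prec(\lambda^2)$ by \eqref{rbound}. The main terms are given by \eqref{scalar}, where the factor $e^{ik\cdot(x-y)}$ costs $\jp{x-y}$. This proves (b).

\paragraph{The antisymmetric part.} For Hermitian $P$, $P'$, let $\mathfrak b(P,P')=\Im\tr(PBP'A)$. This form is real bilinear and antisymmetric. Expanding $M=\Re M+i\Im M$ gives
\[
q(B,A)-q(A,B)=4\int\mathfrak b(\Im M,\Re M)\,dk .
\]
Write $\tilde\Pi=\Pi'+i\lambda^2\Pi''$, with $\Pi'$ and $\Pi''$ Hermitian. By \eqref{pert}, $\Pi'=\Pi$ and $2\Pi''=S\nu\Pi+\Pi\nu S$, up to $O_\prec(\lambda^2)$. The antisymmetry of $\mathfrak b$ gives the exact cancellation
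\[
\mathfrak b\big(\Im(r\tilde\Pi),\Re(r\tilde\Pi)\big)=-\lambda^2|r|^2\,\mathfrak b(\Pi',\Pi'').
\]
Since $\Im T\prec\lambda^2$, we obtain
\[
\mathfrak b(\Im M,\Re M)=\chi\,(\Im r)\,\mathfrak b(\Pi,T_0)-\tfrac12\chi^2\lambda^2|r|^2\,\mathfrak b(\Pi,S\nu\Pi+\Pi\nu S)+O_\prec\big(\lambda^2(1+\chi|r|)\big).
\]
On $\Sigma_E$, we have $\mathfrak b(\Pi,T_0)=\omega(B,A)$ and
\[
\mathfrak b(\Pi,S\nu\Pi+\Pi\nu S)=A_\Pi\,\omega(B,\nu)+B_\Pi\,\omega(\nu,A).
\]
By \eqref{scalar}, it follows that
\[
q(B,A)-q(A,B)=4\pi\int\Big(\omega(B,A)-\frac{A_\Pi}{\Gamma_m}\omega(B,\nu)-\frac{B_\Pi}{\Gamma_m}\omega(\nu,A)\Big)d\mu+O_\prec(\lambda^2).
\]
This is (c), because $\omega(\nu,\nu)=0$.\qed

\subsection{Proof of Lemma \ref{lemstreda}}\label{secstreda}

Let $t=e-e'$. Since $\mathfrak m_{21}(de,de')=\mathfrak m_{12}(de',de)$, formula \eqref{kubo} gives
\begin{equation}\label{hall}
\sigma^H=i\iint\frac{f(e)-f(e')}{t^2+\eta^2}\,d\mathfrak m_{12}.
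\end{equation}
Define real functions $g_\eta$ and $\check g_\eta$ by
\[
\int \frac{g(E)\,dE}{e-E-i\eta/2}=\pi(\check g_\eta+ig_\eta)(e).
\]
With $|D|=(-\partial_e^2)^{1/2}$, we have $g_\eta=e^{-\eta|D|/2}g$ and $\check g_\eta'=|D|g_\eta$. A partial fraction decomposition of $(e-z)^{-1}(e'-\bar z)^{-1}$ yields
\[
\sigma^H-\int gF^H\,dE=i\iint D_\eta\,d\mathfrak m_{12},\qquad D_\eta=\frac{U_\eta}{t^2+\eta^2},
\]
where
\[
U_\eta=f(e)-f(e')+\frac t2\big(g_\eta(e)+g_\eta(e')\big)+\frac\eta2\big(\check g_\eta(e)-\check g_\eta(e')\big).
\]
The trapezoidal rule gives $|U_0|\le C|t|^3$. A Taylor expansion in $\eta$ gives
\[
U_\eta-U_0=\frac\eta2\Big(\int_{e'}^e|D|g-\frac t2\big(|D|g(e)+|D|g(e')\big)\Big)+O(\eta^2|t|)=O(\eta t^2+\eta^2|t|).
\]
Hence $\|D_\eta-D_0\|_\infty\le C\eta$, where $D_0=U_0/t^2$ is continuous and vanishes at infinity.

As $\lambda\to0$, $H$ converges to $H_0$ in the strong resolvent sense. The measures $\mathfrak m_{12}$ therefore converge to that of $H_0$ on products $\psi(e)\tilde\psi(e')$ of continuous functions vanishing at infinity. Their total variations are bounded, so they also converge on $D_0$. Thus $\sigma^H-\int gF^H$ differs by $o(1)$ from its value at $\lambda=0$.

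It remains to find the limit of $\sigma^H(0,\eta)$. Let $\eps_a$ and $\Pi_a$ be the eigenvalues and eigenprojections of $h(k)$. By \eqref{hall},
\[
\sigma^H(0,\eta)=i\int g(E)\int\sum_{\eps_a<E<\eps_b}\frac{\tr(\Pi_av_2\Pi_bv_1-\Pi_av_1\Pi_bv_2)}{(\eps_a-\eps_b)^2+\eta^2}\,dk\,dE .
\]
By (A1), $\eps_b-\eps_a\ge\operatorname{dist}(I_0,\partial I)$ in this sum, so we may let $\eta\to0$. Since $\Pi_a(\partial_j\Pi_E)\Pi_b=\Pi_av_j\Pi_b/(\eps_a-\eps_b)$, the limit is $\int g\,\sigma^{\rm int}dE$.\qed

\subsection{Proof of Theorem \ref{thm:edge}}\label{secedge}

The four terms and $\Omega$ are the $(1,2)$ components of two-forms, so we may work in any linear coordinates. They are unchanged by a translation in $k$, and by $(h,E,s)\to(ch,cE,s/c)$ with $c>0$. After these operations and a linear map of determinant one, we may assume that
\[
k_0=0,\qquad\eps(k)=E_0+|k|^2+O(|k|^3).
\]
The sites now form a lattice of covolume one. With $k_F=\sqrt{E-E_0}$, we have
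\[
n\sim\frac{k_F^3}{6\pi^2},\qquad\gamma\sim\frac{k_F}{2\pi}.
\]
In the variable $k/k_F$, the surface $\Sigma_E$ and the probability measure $2\pi\mu/\gamma$ converge smoothly to the unit sphere and its uniform measure. We set $\Omega_{ab}=-2\Im\tr(\Pi\partial_a\Pi\partial_b\Pi)(0)$, so that $\Omega_{12}=\Omega$, and $\Omega(p,p')=\sum\Omega_{ab}p_ap'_b$.

The collision kernel is $1+O(k_F^2)$, with all derivatives in the rescaled variables. On functions of mean zero, it follows that $s+\cL=(s+\gamma)(1+O(k_F^2))$. Hence, in the same smooth sense,
\begin{equation}\label{elledge}
\gamma\ell_j=\theta\big(2k_j+O(k_F^2)\big),\qquad\int\ell_j\,d\mu=0 .
\end{equation}

\paragraph{The non-crossing terms.} The Berry curvature is additive on orthogonal projections. So $\sigma^{\rm int}(E)-\sigma^{\rm int}(E_0)$ is minus the integral over the pocket of $i\tr(\Pi[\partial_1\Pi,\partial_2\Pi])$, which gives $-n\Omega+o(n)$.

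Next, $\Pi v_jS=-\Pi\partial_j\Pi$, and therefore
\[
\omega(v_j,\Pi(k'))=-\frac12\sum_b\Omega_{jb}(k-k')_b+O(k_F^2).
\]
With \eqref{elledge}, each of the two terms of $\sigma^{\rm sj}$ equals $\frac\gamma{2\pi}\cdot\frac23\theta\Omega k_F^2+o(n)=\theta n\Omega+o(n)$.

Finally $(1-\Pi(k))\Pi(k')=O(k_F)$, so $(1-\Pi)\cK\ell_j=O(k_F^2)$. This gives $\sigma^{\rm sk}=O(k_F^5)$.

\paragraph{Estimates on the kernels.} Fix a cutoff $\chi_0$ equal to one near $0$, with small support. Consider the scalar symbols $\rho=\chi_0/(\eps-E-i0)$ and $a_j=2\pi\ell_j\mu$. For a smooth $\psi$, a multi-index $\alpha$ with $|\alpha|\le3$, and $t=k_F\jp y$, we have
\begin{equation}\label{kern}
\begin{aligned}
|(k^\alpha\psi\rho)_{y0}|&\le Ck_F^{1+|\alpha|}\,t^{-1}(1+t^{-1})^{|\alpha|},\\
|(k^\alpha\psi a_j)_{y0}|&\le Ck_F^{1+|\alpha|}\min(t,t^{-1})(1+t^{-1})^{|\alpha|},
\end{aligned}
\end{equation}
where $C$ is controlled by finitely many derivatives of $\psi$.

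The second bound follows from \eqref{elledge}, by stationary phase when $t\geq1$; when $t\le 1$ and $\alpha=0$ we use the vanishing mean. For the first, we decompose $\rho$ dyadically in $|k|$. After rescaling, the argument of Proposition \ref{propM}(a) bounds the part $|k|\le Ck_F$ by $Ck_F^{1+|\alpha|}/(1+t)$. A part $|k|\sim\varrho\ge Ck_F$ is smooth, and contributes at most $C\varrho^{1+|\alpha|}(1+\varrho|y|)^{-10}$. We then sum over $\varrho\le 1$.

Each rescaled piece converges as $k_F\to0$. Take $\psi=1$ and $x=k_Fy$ in a compact subset of $\Rm^3\setminus\{0\}$. Divided by $k_F^{1+|\alpha|}$, the two kernels in \eqref{kern} are then, up to $o(1)$,
\[
(-i\nabla)^\alpha\Phi(x)\quad\text{and}\quad2i\theta(-i\nabla)^\alpha\varphi_j(x),\qquad\Phi=\frac{e^{ir}}{4\pi r},\quad\varphi_j=j_1(r)\frac{x_j}r .
\]
From now on $r=|x|$, and $j_0=\sin r/r$, $j_1=-j_0'$ are the spherical Bessel functions.

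\paragraph{Reduction of the crossed term.} The symbol $R-\rho\Pi$ is smooth uniformly in $E$, so its kernel decays rapidly. Also $|R_{y0}|\le C$ and $|(J_j)_{y0}|\le Ck_F^2\jp y$. Replacing $R$ with $\rho\Pi$ in \eqref{defX} therefore costs $O(k_F^4)$.

For scalar symbols $b_1,\dots,b_4$ and a product weight $w=\psi_1\otimes\dots\otimes\psi_4$, let
\[
\qf{b_1,b_2,b_3,b_4}_w=\sum_y(\psi_1b_1)_{0y}(\psi_2b_2)_{y0}(\psi_3b_3)_{0y}(\psi_4b_4)_{y0}.
\]
We extend this to smooth $w(p_1,\dots,p_4)$ by Fourier series; this is possible since the kernels are in $\ell^4$. With $w=\tr(\Pi(p_1)\Pi(p_2)\Pi(p_3)\Pi(p_4))$,
\[
\cX_{12}=\qf{\rho,\rho,a_2,a_1}_w+\qf{\rho,a_2,\bar\rho,a_1}_w+\qf{a_2,\bar\rho,\bar\rho,a_1}_w+O(k_F^4).
\]
In each term, the exchange of $a_1$ and $a_2$ is a reflection of the cyclic order of the four slots. Such a reflection preserves the sum, up to $y\to-y$, and changes $w$ into $\bar w$. Hence $\frac12(\cX_{12}-\cX_{21})$ is given by the same formula with $i\Im w$ in place of $w$.

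Write $\Pi=uu^*$ with $u$ a smooth unit vector and $u(0)^*u(k)>0$. Then $\Im\, u(p)^*u(p')=-\frac12\Omega(p,p')$ up to third order terms. With indices modulo $4$,
\[
\Im w=-\frac12\sum_{l=1}^4\Omega(p_l,p_{l+1})+\sum_{|\alpha|=3}p^\alpha w_\alpha(p),\qquad w_\alpha\text{ smooth}.
\]
We expand each $w_\alpha$ in Fourier series and use \eqref{kern}. The cubic terms contribute at most
\[
C\sum_yk_F^7\,t^{-3}(1+t)^{-1}=O(k_F^4|\log k_F|).
\]
For the quadratic terms, the summand is bounded by $Ck_F^6\,t^{-2}(1+t)^{-2}$. The Riemann sums thus converge by dominated convergence. With $\{f,f'\}=\sum\Omega_{ab}\partial_af\partial_bf'$, we obtain
\begin{equation}\label{cont}
2\pi\sigma^\times=k_F^3(I_1+I_2+I_3)+o(k_F^3),
\end{equation}
where each of $I_1,I_2,I_3$ has the form $-\frac i2\int\sum_l\{f_l,f_{l+1}\}f_{l+2}f_{l+3}\,dx$. The quadruples $(f_1,\dots,f_4)$ are respectively
\[
(\Phi,\Phi,-2i\theta\varphi_2,2i\theta\varphi_1),\qquad(\Phi,2i\theta\varphi_2,\bar\Phi,2i\theta\varphi_1),\qquad(-2i\theta\varphi_2,\bar\Phi,\bar\Phi,2i\theta\varphi_1).
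\]

\paragraph{Evaluation of the integrals.} We have $\{\Phi,\varphi_j\}=\Phi'j_1r^{-2}\sum_a\Omega_{aj}x_a$, and $\Im(\bar\Phi\Phi')=(4\pi r)^{-2}$. Averaging over directions,
\[
I_2=-\frac83\theta^2\Omega\int\Im(\bar\Phi\Phi')\frac{j_1^2}r\,dx=-\frac{2\theta^2\Omega}{3\pi}\int_0^\infty\frac{j_1^2}r\,dr=-\frac{\theta^2\Omega}{6\pi}.
\]
In the last step we used $(j_0^2+j_1^2)'=-4j_1^2/r$.

An integration by parts gives $I_1=-4i\theta^2\int\Phi^2\{\varphi_2,\varphi_1\}\,dx$, and $I_3=\bar I_1$. Let $\mathbf e$, $\mathbf e'$ be independent uniform unit vectors. Then $\varphi_j=-i\,\E[\mathbf e_je^{i\mathbf e\cdot x}]$, so
\[
\{\varphi_2,\varphi_1\}=\E\big[\mathbf e_2\mathbf e_1'\,\Omega(\mathbf e,\mathbf e')\,e^{i(\mathbf e+\mathbf e')\cdot x}\big].
\]
The variable $u=|\mathbf e+\mathbf e'|/2$ has density $2u$ on $(0,1)$. Given $u$, the mean of $\mathbf e_2\mathbf e_1'\Omega(\mathbf e,\mathbf e')$ is $-\frac16\Omega|\mathbf e\times\mathbf e'|^2=-\frac23\Omega u^2(1-u^2)$. Inserting a factor $e^{-\delta r}$ and letting $\delta\to0$,
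\[
\int\Im(\Phi^2)\,e^{i(\mathbf e+\mathbf e')\cdot x}dx=\frac1{8\pi u}\int_0^\infty\frac{\sin2r\,\sin2ur}r\,dr=\frac1{16\pi u}\log\frac{1+u}{1-u}.
\]
The regularized integrals increase to this limit, which justifies the exchange with the expectation. Therefore
\[
I_1+I_3=8\theta^2\int\Im(\Phi^2)\{\varphi_2,\varphi_1\}\,dx=-\frac{2\theta^2\Omega}{3\pi}\int_0^1(u^2-u^4)\log\frac{1+u}{1-u}\,du .
\]
By the power series of the logarithm, the last integral equals
\[
\Big(\frac13+\frac23\log2\Big)-\Big(\frac3{10}+\frac25\log2\Big)=\frac1{30}+\frac4{15}\log2 .
\]
Returning to \eqref{cont}, we conclude that
\[
\sigma^\times=-\frac{k_F^3}{6\pi^2}\,\theta^2\Omega\Big(\frac12+\frac1{15}+\frac8{15}\log2\Big)+o(k_F^3)=-\frac{17+16\log2}{30}\,\theta^2n\Omega+o(n).
\]
The theorem is proved.\qed

\section{Conclusion}\label{secconc}

For a three-dimensional lattice metal with a curved Fermi surface and independent Gaussian impurities, we have obtained the weak disorder limit of the anomalous Hall conductivity. It is an explicit functional of the band structure and of the solution of the Boltzmann equation. At a band edge with scalar disorder, neither the Berry curvature alone nor the non-crossing approximation gives the right value.

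Three questions are not settled here. The first is the order of the limits: we allow $\eta$ down to $\lambda^{2+\kappa}$, but we do not let $\eta\to0$ at fixed $\lambda$. The second is non-Gaussian disorder, for which the third cumulant is expected to produce the larger skew scattering of Smit. The third is dimension two. There the free Green's function fails logarithmically to be in $\ell^4$, so the corrector \eqref{corrector} is no longer local, and the formula of \cite{Ado} remains to be proved.

\end{document}
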